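\documentclass[11pt,reqno]{amsart}
\usepackage[a4paper,margin=28mm]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage{booktabs,array,enumitem}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\CC}{\mathbb C}
\newcommand{\PP}{\mathbb P}
\newcommand{\cO}{\mathcal O}
\newcommand{\cI}{\mathcal I}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cM}{\mathcal M}
\newcommand{\m}{\mathfrak m}
\newcommand{\tC}{\mathrm C}
\newcommand{\tT}{\mathrm T}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Proj}{Proj}
\DeclareMathOperator{\Nm}{Nm}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
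\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Jac}{Jac}
\DeclareMathOperator{\Sing}{Sing}

\title[Primitive Type III contractions]
{Primitive Type III contractions: normal forms, singular base curves,
quintic threefolds, and GV invariants}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 14E30, 14J32; Secondary 14B05, 14N35, 16G20}
\keywords{Crepant contraction, compound Du Val singularity, conductor,
cubic algebra, contraction algebra, Gopakumar--Vafa invariant}

\begin{document}
\begin{abstract}
We classify, complete locally, the extremal crepant contractions of a
divisor to a curve on a smooth threefold. They were long believed to be
conic bundles over smooth curves, and one exception, with contraction
algebra $E_{6,\infty}$, was found recently. We show that there are six
types, three of which are infinite series. In three of the types the fibre
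is a conic. In the other three it is a degenerate twisted cubic, and the
base curve has a non-planar triple point. The alternative between conics
and twisted cubics holds for all terminal threefolds, up to a cyclic
quotient. Every normal form occurs, and each of the three triple points
occurs on a quintic whose crepant resolution is a simply connected
Calabi--Yau threefold of Picard number two. We also compute the
Gopakumar--Vafa invariants over a singular base curve; the invariant of
degree three is the number of its singular points.
\end{abstract}
\maketitle

\section{Introduction}

A primitive birational contraction of a Calabi--Yau threefold contracts
finitely many curves, a divisor to a point, or a divisor to a curve
\cite{Wil92}. The last case is called Type III. Its standard description,
\cite[Proposition~3.1]{Wil97}, says that on a smooth threefold the base
curve is smooth and the exceptional divisor is a conic bundle over it.
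This statement is used in the smoothing theory of Calabi--Yau threefolds
\cite[Theorem~1.1]{Gro97}, in their curve counting \cite{Wil99}, and in the
study of other threefolds \cite[1.8]{JPR}, \cite[Proposition~3.2]{Lutz}.

Brown and Wemyss recently showed that the statement has an exception
\cite[\S1.6]{BW26}. They list the contraction algebras of smooth crepant
divisor-to-curve contractions with irreducible fibre. The last algebra on
their list is $E_{6,\infty}=\Jac(x^3+xy^3)$, and they realize it by an
affine example with singular base curve. They believe that example to be
unique, and they record that the analogues of the Katz--Morrison theorem
\cite{KaMo} and of the Donovan--Wemyss conjecture are open in this setting.
Pan studied $E_{6,\infty}$ as an order and computed its centre to be
$\CC[[u^3,u^4,u^5]]$ \cite[Theorem~7.1]{Pan}, which is the ring of the
singular base curve. These results do not classify the contractions
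themselves, and they do not cover reducible fibres, which primitive
contractions often have.

The present paper gives the classification, with no assumption on the
fibre. The $E_{6,\infty}$ contraction is the only exception with an
irreducible fibre, but there are infinitely many others.

Throughout, varieties are quasi-projective over $\CC$. A \emph{primitive
Type III contraction} is a projective birational morphism $f\colon X\to Y$
of normal threefolds such that $X$ is $\mathbb Q$-factorial and terminal,
$\rho(X/Y)=1$, $K_X$ is numerically trivial over $Y$, and $f$ contracts a
prime divisor $E$ onto a curve $\Gamma$. Then $-E$ is $f$-ample and
$K_X=f^*K_Y$; if $X$ is smooth, $K_Y$ is Cartier. The curve $\Gamma$ is
always reduced, fibres are scheme-theoretic, and $t^\infty$ means $0$.

Our first result is the list of normal forms.

\begin{theorem}\label{thm:main}
Let $f\colon X\to Y$ be a primitive Type III contraction with $X$ smooth.
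Then $f$ is the blow-up of $\Gamma$. At each $o\in\Gamma$ the completion of
$Y$ is the hypersurface $w^2=D$ for exactly one $D$ in the following table,
where $1\le n\le\infty$ in types $\tC_{2,n},\tC_{3,n}$ and $1\le n<\infty$
in type $\tT_{2,n}$.
\begin{center}\upshape\small
\begin{tabular}{lllll}
\toprule
Type & $D$ & $(\Gamma,o)$ & $f^{-1}(o)$ & $\delta(o)$\\
\midrule
$\tC_1$ & $y^2+z^2$ & smooth & smooth conic & $0$\\
$\tC_{2,n}$ & $y^2+z^2(z-t^n)$ & smooth & line pair & $2n$\\
$\tC_{3,n}$ & $ty^2+z^2(z-t^n)$ & smooth & double line & $2n+2$\\
\midrule
$\tT_1$ & $xyz$ & three axes & three concurrent lines & $3$\\
$\tT_{2,n}$ & $t\bigl(y^2+z^2(z-t^n)\bigr)$ & cusp and transversal line
 & line and double line & $2n+3$\\
$\tT_3$ & $z^3-3x^2yz+xy^3+x^5$ & $r\mapsto(r^3,r^4,r^5)$ & triple line & $7$\\
\bottomrule
\end{tabular}
\end{center}
Conversely, every entry occurs for some primitive Type III contraction of a
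smooth threefold.
\end{theorem}

Here $\delta(o)$ is the length of the Hilbert scheme of $X$ at the lines
over $o$. Type $\tT_3$ is the example of \cite{BW26}. The analogues of the
Katz--Morrison theorem and the Donovan--Wemyss conjecture for primitive
Type III contractions follow; see Corollary~\ref{cor:DW}.

The division into conics and cubics does not depend on smoothness. Let $S$
be a power series ring in three variables, with maximal ideal $\m$. By a
\emph{cubic algebra} we mean $\Lambda=S[u]/(c)$ with $c$ monic of degree
three. It has a norm $\Nm\colon\Lambda\to S$ and a quadratic adjoint map
$a\mapsto a^\sharp$, with $aa^\sharp=\Nm(a)$.

\begin{theorem}\label{thm:terminal}
Let $f\colon X\to Y$ be any primitive Type III contraction, and let
$o\in\Gamma$. If $K_Y$ is Cartier at $o$, then near $o$ the map $f$ is the
blow-up of $\Gamma$, one has $\widehat\cO_{Y,o}\cong S[[w]]/(w^2-D)$, and
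one of the following holds.
\begin{enumerate}
\item[\rm(C)] The ideal of $\Gamma$ is $(w,g_1,g_2)$ with $g_i\in\m$, and
$D$ is a quadratic form in $g_1,g_2$ with coefficients in $S$. The fibre is
a plane conic.
\item[\rm(T)] $D=\Nm(p)$ for a cubic algebra $\Lambda$ and some
$p\in\m\Lambda$. The ideal of $\Gamma$ is generated by $w$ and the three
coefficients of $p^\sharp$. The fibre is the cone in $\PP^3$ over the
length-three subscheme $\Spec\Lambda/\m\Lambda$ of a smooth conic.
\end{enumerate}
If $K_Y$ has index $r$ at $o$, then over $\widehat\cO_{Y,o}$ the map $f$ is
the quotient by $\mu_r$ of a blow-up of one of these two forms. In
particular every fibre has at most three irreducible components.
\end{theorem}

Our third result shows that the standard description fails in its original,
projective Calabi--Yau setting, and in all three possible ways.

\begin{theorem}\label{thm:quintic}
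Let $c_0(r)$ be $r^3-r$, $r^3-r^2$, or $r^3$, and let $\Gamma\subset\PP^4$
be the rational quintic curve
\begin{equation}\label{eq:curve}
 r\longmapsto\bigl(1:c_0(r):rc_0(r):r^2c_0(r):0\bigr).
\end{equation}
Let $Y$ be a general quintic threefold singular along $\Gamma$, and let $X$
be its blow-up along $\Gamma$. Then $X$ is a smooth simply connected
Calabi--Yau threefold of Picard number two, and $X\to Y$ is a primitive
Type III contraction. At $o=(1:0:0:0:0)$ it has type $\tT_1$, type
$\tT_{2,n}$ for some $n$, or type $\tT_3$, respectively.
\end{theorem}

The cubic fibres are visible in curve counting. Let $n_j$ be the genus-zero
Gopakumar--Vafa invariant, in the sense of Katz \cite{Katz}, of contracted
curves of degree $j$ with respect to $-E$.

\begin{theorem}\label{thm:gv}
Let $f$ be a primitive Type III contraction of a smooth projective
Calabi--Yau threefold. Assume that the general fibre of $E\to\Gamma$ is
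irreducible, as it always is when $\Gamma$ is singular. If $g$ is the
geometric genus of $\Gamma$, then
\[
 n_1=\sum_{o\in\Gamma}\delta(o),\qquad n_2=2g-2,\qquad
 n_3=\#\Sing\Gamma,\qquad n_j=0\quad(j>3).
\]
\end{theorem}

For smooth $\Gamma$ these numbers agree with those of Wilson \cite{Wil99},
who also analysed the local equations in the conic case. Contractions with
a double line as fibre were constructed in \cite{BW25}. The local model
$\tT_1$ is the familiar symmetric crepant resolution of
$\CC^3/(\mathbb Z/2)^2$, and triple points of curves of $A_1$ singularities
are known in F-theory as a source of three-index symmetric matter
\cite{KT}.

The proofs are commutative. We write $Y$ as a double cover and identify the
ideal of $\Gamma$ with the conductor of the branch surface. This surface
has multiplicity at most three, so its normalization is generated by two or
three elements, and these are the cases (C) and (T). The description of a
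conductor by minors of a presentation matrix is classical; see \cite{MP}.

The paper is organized as follows. Section~\ref{sec:germs} proves
Theorem~\ref{thm:terminal}. Section~\ref{sec:forms} determines the smooth
germs. In Section~\ref{sec:gv} we compute the Hilbert schemes of curves in
the fibres and prove Theorem~\ref{thm:gv}. Section~\ref{sec:global}
constructs projective models, proves Theorem~\ref{thm:quintic}, and
completes Theorem~\ref{thm:main}. Appendices~\ref{app:double}
and~\ref{app:triple} contain two reductions to normal form.

\section{Type III germs and their branch surfaces}\label{sec:germs}

\subsection{The formal germ and a blow-up lemma}

Primitivity is not a local property, so we work with its local
consequences. Let $f\colon X\to Y$ be a projective birational crepant
morphism of normal threefolds, with $X$ terminal, $K_Y$ Cartier, and fibres
of dimension at most one. Suppose that the exceptional locus is a reduced
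$\mathbb Q$-Cartier divisor $E$ and that $-E$ is $f$-ample. The base change
of $f$ to $R=\widehat\cO_{Y,o}$, for a point $o$ of $\Gamma=f(E)$, is
called a \emph{Type III germ}. We keep the letters $X,Y,E,\Gamma$ after
base change; both $E$ and $\Gamma$ may be reducible. The germ is
\emph{smooth} if $X$ is regular.

Write $F$ for the closed fibre, $L=\cO_X(-E)$, and $I\subset R$ for the
ideal of $\Gamma$. Since $R$ has rational singularities, $H^1(\cO_X)=0$.
Moreover $H^2$ vanishes for all coherent sheaves on $X$.

\begin{lemma}\label{lem:germ}
For a Type III germ the following hold.
\begin{enumerate}[label=\rm(\roman*)]
\item $E$ is Cartier, $\Sing Y=\Gamma$, and the transversal singularity
along each branch of $\Gamma$ is $A_1$ or $A_2$.
\item $R$ is compound Du Val. Thus $R=S[[w]]/(w^2-D)$ with $D$ reduced and
$2\le\ord D\le3$.
\item $H^0(L^k)=I^k$ for all $k\ge0$, and $X$ is the blow-up of $I$.
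\end{enumerate}
\end{lemma}

\begin{proof}
On a Gorenstein terminal threefold every $\mathbb Q$-Cartier Weil divisor
is Cartier \cite[Lemma~5.1]{Kaw}, and the singularities are isolated. Over
a generic point of $\Gamma$, the map $f$ is the minimal resolution of a Du
Val singularity. An exceptional curve meeting $v$ others has degree $2-v$
with respect to $-E$. Ampleness gives $v\le1$, proving (i).

As $X$ is terminal, the only crepant exceptional divisors over $Y$ are the
components of $E$, and none has centre $o$. An index one canonical
threefold point with this property is compound Du Val
\cite[Theorems~5.34 and~5.35]{KM}. Normality of $R$ makes $D$ reduced.

For (iii) we use Lipman's argument \cite[\S7]{Lip}. In this situation a
line bundle of nonnegative degree on each component of $F$ is globally
generated \cite[\S3.4]{VdB}. Choose a surjection $\cO_X^a\to L$ which is
surjective on global sections, and let $\mathcal K$ be its kernel. Then
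$H^1(\mathcal K)=0$. The sheaf $\mathcal K\otimes L^k$ is a quotient of a
sum of copies of $\mathcal K$, so its $H^1$ vanishes too. Hence
$H^0(L)\otimes H^0(L^k)\to H^0(L^{k+1})$ is onto. Since $H^0(L)=I$ and $L$
is ample, (iii) follows.
\end{proof}

A unit factor in $D$ can be absorbed into $w$, and we do so without
comment.

\subsection{Cubic algebras and the cubic chart}

In a cubic algebra, multiplication by $a^\sharp$ is the adjugate of
multiplication by $a$. We use the identities
\[
 (a^\sharp)^\sharp=\Nm(a)a,\qquad \Nm(a^\sharp)=\Nm(a)^2,\qquad
 (ab)^\sharp=a^\sharp b^\sharp,
\]
and $(\kappa+a)^\sharp=\kappa^2+\kappa(\Tr a-a)+a^\sharp$ for a scalar
$\kappa$. All of them can be checked in the split algebra. In the algebras
$S^3$, $S\times S[u]/(u^2-d)$, and $S[u]/(u^3-d)$ one has, respectively,
\begin{align}
 (\gamma_0,\gamma_1,\gamma_2)^\sharp
 &=(\gamma_1\gamma_2,\ \gamma_0\gamma_2,\ \gamma_0\gamma_1),\label{eq:s1}\\
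 (\gamma_0,\gamma_1+\gamma_2u)^\sharp
 &=(\gamma_1^2-d\gamma_2^2,\ \gamma_0\gamma_1-\gamma_0\gamma_2u),\label{eq:s2}\\
 (\gamma_0+\gamma_1u+\gamma_2u^2)^\sharp
 &=(\gamma_0^2-d\gamma_1\gamma_2)+(d\gamma_2^2-\gamma_0\gamma_1)u
  +(\gamma_1^2-\gamma_0\gamma_2)u^2.\label{eq:s3}
\end{align}
With $d=0$ these formulas cover all possibilities for $\Lambda/\m\Lambda$.
In each case the three quadrics are the maximal minors of a $2\times3$
matrix of linear forms. They define a Cohen--Macaulay cone over a scheme of
length three.

Let $A$ be $S$, or an Artin local $S$-algebra with residue field $\CC$, and
put $\Lambda_A=\Lambda\otimes_SA$. For a root $\rho$ of $c$ in an
$A$-algebra put $q_\rho=c(u)/(u-\rho)$. Then $q_\rho=(u-\rho)^\sharp$ and
$\Nm(u-\rho)=0$, so $q_\rho^\sharp=0$. The coefficients of $q_\rho$ are
monic polynomials in $\rho$ of degrees $0,1,2$. Hence $\rho\mapsto q_\rho$
embeds $\Spec\Lambda_A$ in a smooth conic of the plane $\PP^2_A$ of lines
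in $\Lambda_A$, and
\begin{equation}\label{eq:base}
 \Spec\Lambda_A\xrightarrow{\ \sim\ }\{G^\sharp=0\}\subset\PP^2_A.
\end{equation}
Indeed, the target has closed fibre of length three and contains the
source, which is flat of length three.

\begin{lemma}\label{lem:chart}
Let $p\in\m\Lambda$ with $D=\Nm(p)\ne0$, and put
$Y=\Spec S[[w]]/(w^2-D)$. Suppose that $(w,p^\sharp)$ defines a curve
$\Gamma\subset Y$. Let $X\subset\PP^3_Y$ be the blow-up of this ideal, with
corresponding homogeneous coordinates $(W:G)$. Then:
\begin{enumerate}[label=\rm(\roman*)]
\item the chart $W\ne0$, with $\gamma=G/W$, is
$\Spec S[\gamma_0,\gamma_1,\gamma_2]/(\gamma^\sharp-p)$, and
$w=\Nm(\gamma)$ on it;
\item $X\cap\{W=0\}$ is a closed subscheme of $\Spec\Lambda/(p)$;
\item the closed fibre of $X$ is the cone $\{G^\sharp=0\}\subset\PP^3$.
\end{enumerate}
\end{lemma}

\begin{proof}
The adjoint identities give the following relations on $X$:
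\begin{equation}\label{eq:rel}
 G^\sharp=W^2p,\qquad Gp=Ww,\qquad wG=Wp^\sharp.
\end{equation}
The projective $S$-scheme $\{G^\sharp=W^2p\}$ has a one-dimensional closed
fibre, so all its fibres have dimension at most one. Let $X'$ be its chart
$\{\gamma^\sharp=p\}$. The function $w=\Nm(\gamma)$ on $X'$ satisfies
$w^2=D$ and $w\gamma=p^\sharp$. Thus $X'$ is a $Y$-scheme containing the
chart $W\ne0$ of $X$, and the two agree over $Y\setminus\Gamma$. The part
of $X'$ over $\Gamma$ has codimension at least four in $\Spec S[\gamma]$.
Therefore $X'$ is a complete intersection of codimension three, with no
associated point over $\Gamma$. This proves (i).

On $W=0$ the relations become $G^\sharp=0$, $Gp=0$, and $w=0$. By
\eqref{eq:base} and $q_\rho p=p(\rho)q_\rho$, they define
$\Spec\Lambda/(p)$. This proves (ii). The closed fibre lies in the cone and
agrees with it on $W\ne0$. That open set is schematically dense in the
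cone, which gives (iii).
\end{proof}

\subsection{The conductor of the branch surface}

Return to a Type III germ. Put $B=S/(D)$, and let $N$ be the normalization
of $B$. We have $I=(w)+JR$, where $J\subset S$ is the radical ideal of the
singular locus of $\Spec B$.

The ring $N$ is Cohen--Macaulay of dimension two. It therefore has a
minimal resolution
\[
 0\longrightarrow S^\nu\xrightarrow{\ M\ }S^\nu\longrightarrow N
 \longrightarrow0
\]
in which the first basis vector maps to $1$. Since $N$ has rank one on each
component of $B$, we may assume $\det M=D$. The entries of $M$ lie in $\m$,
so $\nu\le\ord D\le3$. Also $\nu\ge2$, since $B$ is not normal.

\begin{lemma}\label{lem:conductor}
The ideal $J$ is generated by the first column of the adjugate matrix
$\operatorname{adj}M$.
\end{lemma}

\begin{proof}
The conductor is $\mathfrak c=\{\varphi(1):\varphi\in\Hom_B(N,B)\}$. Such a
$\varphi$ is given by a row vector $\lambda$ over $S$ with $\lambda M=D\mu$
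for some $\mu$, that is, with $\lambda=\mu\operatorname{adj}M$. Hence the
first column of $\operatorname{adj}M$ generates $\mathfrak c$. Moreover
$\mathfrak c\cong\operatorname{coker}M^{\mathsf T}$ has depth two, so
$B/\mathfrak c$ has no embedded point. At a generic point of $\Gamma$ the
ring $B$ is a node or an ordinary cusp, whose conductor is the maximal
ideal. Thus $B/\mathfrak c$ is reduced and $\mathfrak c=J/(D)$. Finally,
$M\operatorname{adj}M=D\cdot\mathrm{id}$ shows that $D$ lies in the ideal
generated by the column.
\end{proof}

\begin{lemma}\label{lem:cubic}
If $\nu=3$, there are a cubic algebra $\Lambda$ and $p\in\m\Lambda$ such
that $N=\Lambda/(p)$, $D=\Nm(p)$, and $J$ is generated by the coefficients
of $p^\sharp$.
\end{lemma}

\begin{proof}
Here $\ord D=3$. Choose coordinates in which $D$ is a Weierstrass cubic in
$z$ over $S_0=\CC[[x,y]]$, and let $\m_0=(x,y)$. Then $N$ is free of rank
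three over $S_0$, and $D$ is the characteristic polynomial of $z\in N$.
Both $\m_0N$ and $\m N$ have colength three, so $z\in\m_0N$. After
translating $z$ by an element of $\m_0$, we may assume $\Tr z=0$.

We claim that $N/\m_0N$ is generated by one element as an algebra. The only
other commutative algebra of dimension three is $\CC[a,b]/(a,b)^2$. In that
case choose a basis $1,e_1,e_2$ of $N$ with $\Tr e_i=0$ and
\[
 e_ie_j=k_{ij}+l_{ij}e_1+m_{ij}e_2,\qquad k_{ij},l_{ij},m_{ij}\in\m_0.
\]
For $i\ne j$, the identity $e_i(e_ie_j)=e_i^2e_j$ gives
$k_{ij},k_{ii}\in\m_0^2$. Consequently $\Tr(e_ie_j)\in\m_0^2$ and
$\Tr(e_ie_je_k)\in\m_0^3$. As $z\in\m_0e_1+\m_0e_2$, we obtain
$\Tr z^2\in\m_0^4$ and $\Tr z^3\in\m_0^6$. Thus $D=z^3+Pz+Q$ with
$P\in\m_0^4$ and $Q\in\m_0^6$. A general hyperplane section of $w^2=D$ then
has order at least six for the weights $(3,2,1)$ on $(w,z,x)$. It is not Du
Val, contrary to Lemma~\ref{lem:germ}(ii). This proves the claim.

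By Nakayama's lemma $N=S_0[u]/(c)$ with $c$ monic and cubic. Put
$\Lambda=S\otimes_{S_0}N$ and $p=z\otimes1-1\otimes z$. Then
$p\in\m\Lambda$, $\Lambda/(p)=N$, and $\Nm(p)=D$. Apply
Lemma~\ref{lem:conductor} to the matrix of multiplication by $p$ in the
basis $1,u,u^2$.
\end{proof}

\subsection{Proof of the structure theorem}

\begin{proof}[Proof of Theorem~\ref{thm:terminal}]
We first prove the alternative for every Type III germ. If $\nu=3$, then
Lemmas~\ref{lem:germ}, \ref{lem:chart} and~\ref{lem:cubic} give (T).

If $\nu=2$, then $J=(g_1,g_2)$ is a complete intersection. Its symbolic
square, which contains $D$, is therefore $J^2$. Write $D=Q(g_1,g_2)$. Let
$P$ be the blow-up of $\Spec S[[w]]$ along the regular sequence
$w,g_1,g_2$. It is a local complete intersection, and so is the Cartier
divisor
\begin{equation}\label{eq:conic}
 \{W^2=Q(G_1,G_2)\}\subset P.
\end{equation}
The fibres of this divisor over $\Gamma$ are conics. Hence it has no
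associated point over $\Gamma$, and it equals the strict transform $X$.
This is (C).

Now let $K_Y$ have index $r$ at $o$. Shrink $Y$, let $Y'\to Y$ be the index
one cover, and let $X'$ be the normalization of $X$ in the function field
of $Y'$. The cover $Y'\to Y$ is \'etale outside finitely many points, so
$X'\to X$ is \'etale in codimension one. Hence $X'$ is terminal
\cite[Proposition~5.20]{KM}, the map $X'\to Y'$ is crepant, and the
pullback of $E$ is reduced. Thus $X'\to Y'$ defines a Type III germ, and
$f$ is its quotient by $\mu_r$.
\end{proof}

\begin{remark}
For singular $X$ there can be no discrete list. For any reduced plane curve
germ $g(z,t)=0$, the blow-up of $w^2=y^2+g^2$ along $(w,y,g)$ is a Type III
germ with that base curve. Its only singularities are isolated, of the form
$ab=g(z,t)$. We do not classify the actions of $\mu_r$ in
Theorem~\ref{thm:terminal}.
\end{remark}

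\section{Normal forms for smooth germs}\label{sec:forms}

\begin{theorem}\label{thm:local}
The smooth Type III germs are exactly the blow-ups, along their reduced
singular loci, of the hypersurfaces in Theorem~\ref{thm:main} and of the
further hypersurface $\tT_{2,\infty}$.
\end{theorem}

Since $X$ is proper over $R$, its regularity can be tested at the closed
points of $F$.

\subsection{The conic germs}

\begin{proposition}\label{prop:conic}
A smooth germ in case {\rm(C)} has type $\tC_1$, $\tC_{2,n}$ or
$\tC_{3,n}$. Conversely, for each of these equations the blow-up of
$(w,y,z)$ is regular.
\end{proposition}

\begin{proof}
We first show that $\Gamma$ is smooth; compare the treatment of planar
singularities in \cite[Proposition~3.1]{Wil97}. If it is not, a linear
change of $g_1,g_2$ gives $g_2\in\m^2$. The conic $F$ has a point with
$G_2=0$. Near that point $P$ is cut out by two equations in a regular
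scheme of dimension six. One of them is $g_2-wG_2$ or $g_2-g_1G_2$,
according to the chart, and has no linear term. So $P$ is singular at a
point of the regular Cartier divisor \eqref{eq:conic}, which is impossible.
We may therefore take $S=\CC[[t,y,z]]$ and $J=(y,z)$.

Suppose $\ord D=2$. After a linear change of $y,z$, Weierstrass preparation
and completion of the square in $y$, none of which changes $J$, we have
$D=y^2+z^2k(z,t)$. The scheme $X$ is regular where $G_2=0$, and its chart
$G_2=1$ is $W^2=G_1^2+k(z,t)$. So $X$ is regular exactly when
$k\notin\m^2$. If $k$ is a unit we get $\tC_1$. If $k(0)=0$ and
$k_z(0)\ne0$, then $k$ is a unit times $z-h(t)$. Absorb the unit by
rescaling $y$ and $w$, and multiply $t$ by a unit to make $h=t^n$. This is
$\tC_{2,n}$. In the remaining case $k_t(0)\ne0=k_z(0)$, and the new
coordinate $z-k$ in place of $t$ gives $\tC_{2,1}$.

Suppose $\ord D=3$. The cubic part of $D$ is $tq(y,z)+k(y,z)$, with $q$
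quadratic and $k$ cubic, and $F$ is the double line $W^2=0$. In a chart
$G_i=1$ write $(y,z)=s(G_1,G_2)$. At a point of $F$ the linear part of
\eqref{eq:conic} is $tq(G_1,G_2)+sk(G_1,G_2)$. So $X$ is regular exactly
when $q$ and $k$ have no common zero in $\PP^1$, that is, when $tq+k$ is an
irreducible plane cubic. Proposition~\ref{prop:double} then gives
$\tC_{3,n}$.

The listed equations satisfy these two regularity criteria.
\end{proof}

\subsection{The cubic germs}

Consider a smooth germ in case (T). At the vertex $\gamma=0$ of $F$, the
equations $\gamma^\sharp=p$ have the same linear parts as $p$. Hence the
three coefficients of $p$, in any basis of $\Lambda$, are coordinates on
$S$. Use Hensel's lemma and a translation of $u$. According as $c\bmod\m$
has three, two, or one distinct roots, we reach one of the forms
\begin{equation}\label{eq:cases}
\begin{array}{lll}
\text{(a)}&\Lambda=S^3,&p=(x,y,z),\\
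\text{(b)}&\Lambda=S\times S[u]/(u^2-d),&p=(t,\ y+zu),\\
\text{(c)}&\Lambda=S[u]/(u^3-eu-d),&p=z+yu+xu^2,
\end{array}
\end{equation}
where $d,e\in\m$ and the displayed coefficients of $p$ are coordinates.
Write $d_x,d_y,d_z,d_t$ for the coefficients of the linear part of $d$.

\begin{proposition}\label{prop:criterion}
For a smooth germ, $d_z\ne0$ in case {\rm(b)} and $d_x\ne0$ in case
{\rm(c)}. Conversely, if a pair $(\Lambda,p)$ as in Lemma~\ref{lem:chart}
has a form \eqref{eq:cases} and satisfies these conditions, then its
blow-up $X$ is regular.
\end{proposition}

\begin{proof}
We begin along $W=0$. The involution $w\mapsto-w$ lifts to $X$. On a chart
$G_i\ne0$, the coordinate ring is generated by invariant functions and the
anti-invariant function $W/G_i$. So the fixed scheme there is $\{W=0\}$,
and it is regular if $X$ is. By Lemma~\ref{lem:chart}(ii) it is a closed
subscheme of the reduced scheme $\Spec N$. It dominates every component of
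$\Spec B$, so it equals $\Spec N$. Thus $\Lambda/(p)$ is regular for a
smooth germ. Conversely, if $\Lambda/(p)$ is regular, then $X$ has
embedding dimension at most three along $W=0$ and is regular there.

The ring $\Lambda/(p)$ is always regular in case (a). It is regular in case
(b) exactly when $(d_t,d_z)\ne(0,0)$, and in case (c) exactly when
$(d_x,d_y)\ne(0,0)$.

It remains to test the points of $F$ with $W\ne0$ and $\gamma\ne0$. Let
$\lambda\in\CC^\times$. By \eqref{eq:s1} and \eqref{eq:s2}, the equations
$\gamma^\sharp=p$ have independent linear parts at all such points in case
(a), and at $(\gamma_0,\gamma_1,\gamma_2)=(\lambda,0,0)$ in case (b). The
only other points are $(0,0,\lambda)$ in cases (b) and (c).

In case (b) the linear parts there are those of
\[
 t+\lambda^2d,\qquad y,\qquad z+\lambda\gamma_0.
\]
They are independent exactly when $(1+\lambda^2d_t,\,d_z)\ne(0,0)$. In case
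(c) we have $u^\sharp=u^2-e$, so $(u^2)^\sharp=e^2+du-eu^2$. With
\eqref{eq:s3} this shows that the linear parts are those of
\[
 z,\qquad y-\lambda^2d,\qquad x+\lambda^2e+\lambda\gamma_0.
\]
They are independent exactly when $(1-\lambda^2d_y,\,d_x)\ne(0,0)$.

If $d_z=0$ in case (b), regularity along $W=0$ forces $d_t\ne0$, and $X$ is
singular at $\lambda^2=-1/d_t$. If $d_x=0$ in case (c), it forces
$d_y\ne0$, and $X$ is singular at $\lambda^2=1/d_y$. Under the stated
conditions all the tests are satisfied.
\end{proof}

\begin{lemma}\label{lem:b}
In case {\rm(b)} with $d_z\ne0$, the hypersurface $w^2=\Nm(p)$ has type
$\tT_{2,n}$ for some $1\le n\le\infty$.
\end{lemma}

\begin{proof}
We have $\Nm(p)=t(y^2-dz^2)$. Prepare the second factor in $y$ and complete
the square, without changing $z$ or $t$. It becomes a unit times
$y_1^2+z^2k(z,t)$, where $y_1=y+za(z,t)$. The quadratic terms show that
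$a(0)=k(0)=0$ and that the unit has constant term $1$. Setting $y_1=0$ then
gives $k\equiv-d|_{y=0}\pmod{\m^2}$, so $k_z(0)\ne0$. The changes used in
Proposition~\ref{prop:conic} make $k=z-t^n$, and they multiply $t$ only by
a unit.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:local}]
Case (C) is Proposition~\ref{prop:conic}. In case (T), form (a) is $\tT_1$.
By Proposition~\ref{prop:criterion}, Lemma~\ref{lem:b} and
Proposition~\ref{prop:triple}, forms (b) and (c) give $\tT_{2,n}$ and
$\tT_3$.

Conversely, the three cubic equations are the norm forms of
\begin{equation}\label{eq:models}
 \text{(a)},\qquad \text{(b) with }d=t^n-z,\qquad
 \text{(c) with }e=0,\ d=x.
\end{equation}
The ideals generated by $p^\sharp$ are
\[
 (yz,zx,xy),\qquad \bigl(y^2+z^2(z-t^n),ty,tz\bigr),\qquad
 (z^2-x^2y,\ x^3-yz,\ y^2-xz).
\]
They define the reduced curves in the table. For every equation on the list
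the blow-up is regular by Propositions~\ref{prop:conic}
and~\ref{prop:criterion}, and it has one-dimensional fibres. The
transversal singularities are $A_1$ or $A_2$ by inspection. For $\tT_3$,
which is weighted homogeneous, it suffices to note that
$z^3-3yz+y^3+1$ has a node at $y=z=1$. So over the generic points of
$\Gamma$ the blow-up is the minimal resolution, with reduced exceptional
divisor. It is therefore a Type III germ. The fibres in the table are read
from \eqref{eq:conic} and Lemma~\ref{lem:chart}(iii).
\end{proof}

Type $\tT_{2,\infty}$ has transversal type $A_2$ along the line and $A_1$
along the cusp. It cannot occur when the global curve $\Gamma$ is
irreducible. In every other cubic germ all branches have type $A_1$.

\section{Curves in the fibre and GV invariants}\label{sec:gv}

\subsection{Lines, conics, and cubics}

Fix a smooth germ in normal form, using \eqref{eq:models} for the cubic
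types. The fibre $F$ is generically curvilinear, so a purely
one-dimensional subscheme $Z\subset F$ is determined by its generic
multiplicities. It is a line, a plane conic, or the whole of a cubic fibre.
In each case $h^0(\cO_Z)=1$ and $h^1(\cO_Z)=0$. Write $H_Z$ for the
completed local ring of the Hilbert scheme of $X$ at $Z$, and put
\[
 H_n=\CC[[a,b]]/(ab,\ b^2+a^{2n}).
\]
For finite $n$ this ring has length $2n+2$.

\begin{proposition}\label{prop:hilb}
\leavevmode
\begin{enumerate}[label=\rm(\roman*)]
\item The product of the rings $H_Z$ over the lines $Z\subset F$ is
\[
\begin{array}{ccccc}
\tC_{2,n}&\tC_{3,n}&\tT_1&\tT_{2,n}&\tT_3\\ \hline
\bigl(\CC[[t]]/(t^n)\bigr)^2&H_n&\CC^3&\CC\times H_n&
\CC[[a,b]]/(b^2-a^3,a^2b).
\end{array}
\]
\item If $Z$ is a conic, then $H_Z$ is a power series ring in one variable.
\item If $Z$ is a cubic fibre, then $H_Z=\CC$.
\end{enumerate}
\end{proposition}

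\begin{proof}
Let $Z_A$ be a deformation of $Z$ in $X$ over an Artin local ring $A$.
Since $H^0(\cO_{Z_A})=A$, it lies over an $A$-point of $Y$. Since
$H^0(L^{-1}|_{Z_A})=0$, it lies in $E$, so this point belongs to
$\Gamma(A)$. In the cubic types the locus $W\ne0$ is schematically dense in
$Z_A$, and we may work in the chart $\gamma^\sharp=p$.

(i) In type $\tC_{2,n}$ the surface $E$ is $W^2=G_1^2-t^nG_2^2$. It
contains the line $W=aG_1+bG_2$ exactly when $a=\pm1$ and $b=t^n=0$. In
type $\tC_{3,n}$ it is $W^2=tG_1^2-t^nG_2^2$, and the conditions are
$t=a^2$, $ab=0$, and $b^2=-t^n$.

In the cubic types we need an $A$-point of $\Spec S$ and an affine line,
with parameter $\lambda$, on which $\gamma^\sharp=p$. The function
$w=\Nm(\gamma)$ is then automatically constant, because
$w=\frac13\Tr(p\gamma)$ while $dw=\Tr(p\,d\gamma)$. Put $\gamma_0=\lambda$
in \eqref{eq:s1} or \eqref{eq:s2}. Constancy of $\gamma^\sharp$ forces
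$\gamma_1=\gamma_2=0$ and $p=0$. So the lines of $\tT_1$ and the reduced
line of $\tT_{2,n}$ are rigid.

For the other line of $\tT_{2,n}$ put $\gamma_2=\lambda$ and
$\gamma_1=a+b\lambda$. Then \eqref{eq:s2} gives $\gamma_0=y=z=0$, $t=a^2$,
$ab=0$, and $b^2=t^n$. This ring is isomorphic to $H_n$. For $\tT_3$ put
$\gamma_2=\lambda$ and $\gamma_1=b+a\lambda$ in \eqref{eq:s3}. The
coefficient of $u^2$ gives $\gamma_0=2ab+a^2\lambda$ and $x=b^2$. The other
two coefficients give
\begin{align*}
 y&=-2ab^2-3a^2b\,\lambda+(b^2-a^3)\lambda^2,\\
 z&=4a^2b^2+(4a^3b-b^3)\lambda+(a^4-ab^2)\lambda^2.
\end{align*}
These are constant exactly when $b^2=a^3$ and $a^2b=0$.

(ii) In the conic types $Z_A$ is contained in the flat conic over a point
of $\Gamma(A)$, so it equals that conic. Hence $H_Z=\CC[[t]]$.

In the cubic types $Z_A$ spans a plane $\Pi\subset\PP^3_A$. Its
intersection with $W=0$ is a flat subscheme of length two of
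\eqref{eq:base}. It corresponds to a factorization $c=(u-r)q$ over $A$, and
it spans the line $G(r)=0$. So $\Pi$ is given by $\gamma(r)=\kappa$ for
some $\kappa\in A$. On $\Pi$ write $\gamma=\kappa+\alpha$ with
$\alpha=(u-r)\eta$ and $\deg\eta\le1$. If $\Nm_q$ is the norm of
$A[u]/(q)$, then
\[
 \gamma^\sharp=\kappa^2+\kappa(\Tr\alpha-\alpha)+\Nm_q(\eta)\,q.
\]
Modulo $q$ this is affine-linear in $\eta$. It is constant on $Z_A$, hence
on $\Pi$. Comparing the coefficient of $u$ at $\eta=0$ and $\eta=1$ gives
$\kappa=0$. It follows that $p=\mu q$ for some $\mu\in A$, and that $Z_A$
is the conic $\Nm_q(\eta)=\mu$. Conversely every such conic lies in $X$.

Now $Aq$ is the annihilator of $u-r$. Hence conics correspond to $A$-points
$\chi\colon\Lambda_A\to A$ with $p\cdot\ker\chi=0$. For $\tT_1$ these form
three disjoint axes. For $\tT_{2,n}$ they form the line $y=z=0$ and, with
$r=\chi(u)$, the curve $(t,y,z)=(0,-r^3,-r^2)$. For $\tT_3$ they form the
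curve $(x,y,z)=(r^3,r^4,r^5)$. In the last two cases $r$ is a free
parameter, so all these schemes are smooth of dimension one.

(iii) Here $w=0$ in $A$, so $Gp=0$ on $Z_A$ by \eqref{eq:rel}. The
coordinates $W,G_0,G_1,G_2$ are a basis of $H^0(L|_{Z_A})$, so $p=0$ in
$\Lambda_A$. Since the coefficients of $p$ generate $\m$, we get
$Z_A\subset F\times\Spec A$. Flatness gives equality.
\end{proof}

\subsection{Consequences for contraction algebras}

The contraction algebra of a smooth germ prorepresents the simultaneous
noncommutative deformations of the sheaves $\cO_{C_i}(-1)$, where the $C_i$
are the reduced components of $F$ \cite{DW}. Its largest commutative
quotient is therefore $\prod_iH_{C_i}$.

\begin{corollary}\label{cor:DW}
The germs in Theorem~\ref{thm:local} are pairwise nonisomorphic. A smooth
Type III germ is determined by its contraction algebra, and even by the
largest commutative quotient of that algebra. The scheme $F$ determines the
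general hyperplane section of $R$: for the six rows of
Theorem~\ref{thm:main} it is $A_1,A_2,D_4,D_4,D_5,E_6$, respectively.
\end{corollary}

\begin{proof}
The commutative quotient is $\CC[[t]]$ for $\tC_1$, and is given by
Proposition~\ref{prop:hilb}(i) otherwise. These rings are distinguished by
the number, lengths, and embedding dimensions of their local factors. The
hyperplane sections are read from the equations. For $\tC_{3,n}$ and
$\tT_1$ the cubic part of $D$ is reduced, which gives $D_4$. For
$\tT_{2,n}$, eliminating $z$ leaves the weighted initial form
$w^2=ty^2+at^4$ with $a\ne0$. For $\tT_3$, eliminating $x$ leaves
$w^2=z^3+ay^4$ with $a\ne0$.
\end{proof}

\subsection{The GV invariants}

Let $f$ be as in Theorem~\ref{thm:gv}. Let $\cM_j$ be the moduli scheme of
stable one-dimensional sheaves with $\chi=1$ whose support is contracted by
$f$ and has degree $j$ with respect to $-E$. Katz's invariant $n_j$ is the
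degree of its virtual class. It equals the Euler characteristic of $\cM_j$
weighted by the Behrend function \cite{Beh}.

\begin{proof}[Proof of Theorem~\ref{thm:gv}]
A sheaf $\mathcal F$ in $\cM_j$ is simple. It is therefore supported over
one point $o$ and annihilated by the maximal ideal of $o$. A nonzero
section of $\mathcal F$ has image $\cO_Z$ for a purely one-dimensional
$Z\subset f^{-1}(o)$, and $\chi(\cO_Z)=1$. By stability all proper nonzero
subsheaves have $\chi\le0$, so $\mathcal F=\cO_Z$. Conversely each such
$\cO_Z$ is stable, since its proper pure quotients have $\chi=1$ and
smaller degree. As $h^0(\cO_Z)=1$ and $h^1(\cO_Z)=0$, the section extends
over every deformation, uniquely up to a unit. Thus the completed local
ring of $\cM_j$ at $\cO_Z$ is $H_Z$.

Now apply Proposition~\ref{prop:hilb}. The scheme $\cM_j$ is empty for
$j>3$, and $\cM_3$ has one reduced point over each singular point of
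$\Gamma$. The scheme $\cM_2$ is a smooth projective curve, finite and
generically bijective over $\Gamma$. It is the normalization of $\Gamma$,
so $n_2=2g-2$. By hypothesis the general point of $\Gamma$ has type
$\tC_1$, and all parameters $n$ are finite. Hence $\cM_1$ is finite. It has
the expected dimension, so $n_1$ is its length $\sum_o\delta(o)$.
\end{proof}

\begin{remark}
The invariants $n_j$ are unchanged by deformation of $X$ \cite{Tho}. A
singular base curve therefore cannot be deformed to the conic bundle case.
Moreover a cubic fibre $F$ has $\Ext^1(\cO_F,\cO_F)=0$, and so
$\Ext^2(\cO_F,\cO_F)=0$ by Serre duality. It persists in all small
deformations of $X$. Thus the corresponding face of the K\"ahler cone does
not disappear, in agreement with the main theorem of \cite{Wil92}. We do
not re-examine the smoothing theorem of \cite{Gro97} for singular $\Gamma$.
\end{remark}

\section{Projective models for the normal forms}\label{sec:global}

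\subsection{A globalization lemma}

Let $\Gamma\subset\PP^4$ be an integral curve, smooth away from a point
$o\in\Gamma$. Let $\cI$ be its ideal sheaf, $\cJ=\cI^{(2)}$ the symbolic
square, and $P'\to\PP^4$ the blow-up of $\cJ$. A nonzero
$\Phi\in H^0(\cJ(m))$ defines a hypersurface $Y_\Phi$. Regarded as a
section of $\cJ\cO_{P'}(m)$, it also defines a Cartier divisor
$X_\Phi\subset P'$. We use the same notation for $\Phi$ in the completed
stalk of $\cJ$ at $o$. Call $\Phi$ \emph{good} if the fibre of $X_\Phi$
over $o$ has dimension at most one and $X_\Phi$ is regular along it.

\begin{lemma}\label{lem:good}
Suppose that $Y_\Phi$ is at $o$ the base of a smooth Type III germ with
base curve $\Gamma$. Then $X_\Phi$ is the total space of that germ. In
particular $\Phi$ is good.
\end{lemma}

\begin{proof}
Work in the completion at $o$. The image of $\cI^{(k)}$ in $R$ lies in
$H^0(L^k)$, which is $I^k$ by Lemma~\ref{lem:germ}(iii). Since $\Phi$ has
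order two along each branch, $\cI^{(k)}\cap(\Phi)=\Phi\cI^{(k-2)}$. Hence
$\cI^{(k)}=\cI^k+\Phi\cI^{(k-2)}$. By induction $\cI^{(2k)}=\cJ^k$, and so
\[
 X_\Phi=\Proj\bigoplus_k\cJ^k/\Phi\cJ^{k-1}=\Proj\bigoplus_kI^{2k}.\qedhere
\]
\end{proof}

\begin{lemma}\label{lem:global}
Let $V\subset H^0(\cJ(m))$ be a subspace, and let $\Sigma\supset\Gamma$ be
a closed subset of dimension at most two. Assume that:
\begin{enumerate}[label=\rm(\roman*)]
\item $V$ generates $\cJ(m)$ along $\Gamma\setminus\{o\}$;
\item $V$ defines an injective morphism on $U=\PP^4\setminus\Sigma$, and
$Y_\Phi\cap\Sigma=\Gamma$ as sets for general $\Phi\in V$;
\item some $\Phi\in V$ is good.
\end{enumerate}
Then for general $\Phi\in V$ the threefold $X_\Phi$ is smooth and simply
connected of Picard number two, and $X_\Phi\to Y_\Phi$ is a primitive Type
III contraction with base curve $\Gamma$.
\end{lemma}

\begin{proof}
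The divisors $X_\Phi$ form a flat family, and the fibre of $P'$ over $o$ is
proper. So a general $\Phi$ is good. Away from $o$, the variety $P'$ is the
blow-up of a smooth curve. By (i), (ii) and Bertini's theorem, a general
$X=X_\Phi$ is smooth everywhere. By (i), its fibres over
$\Gamma\setminus\{o\}$ are conics, and the general one is smooth.

The Lefschetz theorem of \cite[Part~II, \S1.2]{GM} says that, for a
quasi-finite map from a smooth connected fourfold $U$ to a projective
space, the preimage $H$ of a general hyperplane satisfies $\pi_i(U,H)=0$
for $i\le3$. Here $H=Y_\Phi\setminus\Gamma$. Since $\Sigma$ has codimension
at least two, $U$ is simply connected with $b_2(U)=1$. Hence
$Y_\Phi\setminus\Gamma$ is connected and simply connected, with $b_2=1$.

It follows that $X$ is irreducible and $Y_\Phi$ is normal, with transversal
type $A_1$ along $\Gamma$. There is one exceptional prime divisor $E$, it
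is crepant, and $\cJ\cO_X=\cO_X(-2E)$ is relatively ample. As
$X\setminus E\cong Y_\Phi\setminus\Gamma$, the threefold $X$ is simply
connected and $b_2(X)\le2$. The hyperplane class and $E$ are independent.
Thus $\rho(X)=2$ and $\rho(X/Y_\Phi)=1$.
\end{proof}

\subsection{Three quintic threefolds}

\begin{proof}[Proof of Theorem~\ref{thm:quintic}]
Use coordinates $(x_0:x_1:x_2:x_3:w)$, and let $V=H^0(\cJ(5))$. The curve
\eqref{eq:curve} lies on the quadric cone
\[
 \Sigma=\{w=\theta=0\},\qquad\theta=x_1x_3-x_2^2,
\]
with vertex $o$. Identify $\Sigma$ with $\PP(1,1,2)$ by
$(x_1,x_2,x_3)=(s^2,sv,v^2)$. Then $\Gamma$ is the zero locus of the
irreducible form
\[
 \psi=s^5-x_0s^3c_0(v/s)
\]
of weighted degree five. Its derivative in $x_0$ does not vanish on
$\Gamma\setminus\{o\}$, so $\Gamma$ is smooth there. At $o$ it has one
branch for each distinct root of $c_0$.

We first construct a good quintic. Put $x_0=1$, write
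$c_0=u^3+a_2u^2+a_1u$, and set
\[
 c(u)=c_0(u)-x_1,\qquad
 p=x_1(u^2+a_2u+a_1)+x_2(u+a_2)+x_3,\qquad D=\Nm(p).
\]
The coefficients of $p$ are coordinates at $o$. For $c_0=u^3-u$ this is
form (a) of \eqref{eq:cases}. For $c_0=u^3$ it is the model of $\tT_3$ in
\eqref{eq:models}. For $c_0=u^3-u^2$ write $p=p_0+p_1u+p_2u^2$, so that
$p_2=x_1$. Hensel factorization gives form (b) with
\[
 t\equiv p_0+p_1+p_2,\qquad y\equiv p_0,\qquad z\equiv p_1,\qquad
 d\equiv-p_2\equiv y+z-t\pmod{\m^2}.
\]
So Lemma~\ref{lem:b} applies. In all three cases $w^2=D$ is the base of a
smooth cubic germ of the asserted type.

At the point of $\Gamma$ with parameter $r$ we have $c(r)=0$ and
$p=c_0(r)q_r$. Hence $p^\sharp=0$, the matrix of $p$ has rank at most one,
and its determinant $D$ is singular there. Counting branches shows that
$\Gamma$ is the whole singular locus at $o$. The polynomial $D$ is the
resultant of $c$ and $p$. It has degree three in the coefficients of $p$
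and at most two in those of $c$, so $\deg D\le5$. Let $D_5$ be its
homogenization in degree five. Then $D_5\in V$, and $x_0^3w^2-D_5\in V$ is
good by Lemma~\ref{lem:good}.

The lowest form of $D$ is the norm form of $\Lambda/\m\Lambda$, a product
of linear forms. So the irreducible quadric $\theta$ does not divide $D$.
The restriction $D_5|_\Sigma$ is therefore nonzero. It has weighted degree
ten and vanishes twice along $\Gamma$, so
\begin{equation}\label{eq:square}
 D_5|_\Sigma\in\CC^\times\psi^2.
\end{equation}

We now check the first two conditions of Lemma~\ref{lem:global}. At a point
of $\Gamma\setminus\{o\}$ we have $\cI=(w,\theta,h)$, where $h$ is a cubic
restricting to $s\psi$ or $v\psi$ on $\Sigma$. The products
$w^2,w\theta,wh,\theta^2,\theta h$ have degree at most five. By
\eqref{eq:square}, $D_5$ is a unit times $h^2$ modulo these products. This
proves (i). The space $V$ contains $w^4\ell$ and $\theta^2\ell$ for all
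linear forms $\ell$, so it defines an injective morphism on
$\PP^4\setminus\Sigma$. Every element of $V$ restricts to a multiple of
$\psi^2$ on $\Sigma$, and in general to a nonzero one by \eqref{eq:square}.
This proves (ii).

Lemma~\ref{lem:global} now applies. The contraction is the blow-up of
$\Gamma$ by Theorem~\ref{thm:terminal}, and $K_X=f^*K_Y=0$. By
Theorem~\ref{thm:local}, the singularity of $\Gamma$ determines the row of
the table at $o$.
\end{proof}

\subsection{Realization of every normal form}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Theorem~\ref{thm:local} gives the list, and $\tT_{2,\infty}$ was excluded
after its proof. Uniqueness of the entry is Corollary~\ref{cor:DW}, and the
values of $\delta$ are Proposition~\ref{prop:hilb}(i).

Types $\tC_1,\tT_1,\tT_3$ occur in Theorem~\ref{thm:quintic}. Types
$\tC_{2,\infty}$ and $\tC_{3,\infty}$ occur on the blow-up of the affine
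threefold $w^2=ty^2+z^3$ along the $t$-axis. That contraction is primitive,
since its contracted curves form the single family $t=a^2$, $W=aG_1$.

There remain $\tC_{2,n},\tC_{3,n},\tT_{2,n}$ with $n$ finite. Let $\Gamma$
be a line in the first two cases, and the curve \eqref{eq:curve} with
$c_0=r^3-r^2$ in the third. Its germ at $o$ is isomorphic to the base curve
of the normal form, which does not depend on $n$. The isomorphism extends
to the ambient power series rings. So the normal form gives an element
$\widehat\Phi$ of the completed stalk of $\cJ$, and $\widehat\Phi$ is good
by Lemma~\ref{lem:good}.

Fix $k\ge2n+3$. For $m\gg0$ choose $\Phi_1\in H^0(\cJ(m))$ congruent to
$\widehat\Phi$ modulo $\m_o^k\cJ$, and put
\[
 V=\CC\Phi_1+H^0(\m_o^k\cJ(m)),\qquad\Sigma=\Gamma.
\]
Conditions (i) and (ii) of Lemma~\ref{lem:global} hold for $m\gg0$. For
general $\Phi\in V$, the divisors $X_\Phi$ and $X_{\widehat\Phi}$ agree
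modulo $\m_o^k$. They have the same fibre over $o$ and the same tangent
spaces along it, so $\Phi$ is good. We obtain a primitive contraction. For
a line $Z$ in the common fibre, the two rings $H_Z$ agree modulo $\m_o^k$.
The ring for $\widehat\Phi$ is annihilated by $\m_o^{k-1}$. By Nakayama's
lemma so is the other, and the two are isomorphic. By
Corollary~\ref{cor:DW}, the contraction has the prescribed type at $o$.
\end{proof}

\appendix

\section{The double line by successive approximation}\label{app:double}

\begin{proposition}\label{prop:double}
Let $J=(y,z)\subset\CC[[t,y,z]]$, and let $D\in J^2$ have order three and
irreducible cubic part. Up to a unit and a coordinate change preserving
$J$, one has $D=ty^2+z^2(z-t^n)$ for some $1\le n\le\infty$.
\end{proposition}

\begin{proof}
The cubic part is a nodal or cuspidal cubic, singular at $y=z=0$. After a
linear change preserving that point it is
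$D_3=ty^2+z^3-\varepsilon tz^2$, with $\varepsilon\in\{0,1\}$. Consider the
homogeneous ideal
\[
 \mathfrak a=J\,\partial_yD_3+J\,\partial_zD_3+(\partial_tD_3)
 =J\cdot ty+J\cdot(3z^2-2\varepsilon tz)+(y^2-\varepsilon z^2).
\]
It contains, in turn, $tyz$, $yz^2$, $ty^2$, $\varepsilon tz^2$, $z^3$, and
$y^2z$. So $J^2/\mathfrak a$ is spanned in each degree $k\ge4$ by
$t^{k-2}z^2$.

Let $\alpha,\beta\in J$ and $\tau$ be homogeneous of degree $k-2$, where
$k\ge4$. The substitution $(t,y,z)\mapsto(t+\tau,y+\alpha,z+\beta)$
preserves $J$. Modulo $\m^{k+1}$ it changes $D$ by
$\alpha\partial_yD_3+\beta\partial_zD_3+\tau\partial_tD_3$. Applying such
substitutions for $k=4,5,\dots$ gives, in the limit,
\[
 D=ty^2+z^3+h(t)z^2,\qquad h(0)=0.
\]
If $h=0$ we are done. Otherwise write $h=-\lambda(t)t^n$ with $\lambda$ a
unit, substitute $(y,z)\mapsto(\lambda^{3/2}y,\lambda z)$, and divide by
$\lambda^3$.
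\end{proof}

\section{The triple line by weighted reduction}\label{app:triple}

The branch surface of $\tT_3$ is the image of Mond's map germ $H_2$
\cite{Mond}. We include the short determinacy argument that we need.

\begin{proposition}\label{prop:triple}
A Type III germ of the form {\rm(c)} in \eqref{eq:cases}, with $d_x\ne0$,
has type $\tT_3$.
\end{proposition}

\begin{proof}
Multiply $p$ by a constant so that $d_x=1$. In $N=\Lambda/(p)$ the
relations $z=-yu-xu^2$ and $d=u^3-eu$ eliminate $z$ and $x$, so
$N=\CC[[u,y]]$. Modulo $y$ they give $x=u^3+O(u^4)$. Give $u,y$ the weights
$1,4$, and give the target coordinates $x,y,z$ the weights $3,4,5$. The
normalization map $\varphi=(x,y,z)$ is then
\[
 \varphi_0=(u^3,\ y,\ -yu-u^5)
\]
plus terms of higher weight in each component.

Let $O=\CC[u,y]$, and let $B_0\subset O$ be the subring generated by the
components $x,y,z$ of $\varphi_0$. We claim that
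\begin{equation}\label{eq:span}
 O=u^2O+B_0+\CC u,\qquad O=B_0+uB_0+\CC u^2.
\end{equation}
The first equality holds because $y^jz\equiv-y^{j+1}u\pmod{u^2}$. For the
second, $O$ is free over $\CC[x,y]$ on $1,u,u^2$, and
$xu^2=-z-yu$ and $yu^2=-uz-x^2$.

Let $\mathcal T\subset O^3$ be the sum of $B_0^3$ and the $O$-span of
\[
 \partial_u\varphi_0=(3u^2,\,0,\,-y-5u^4),\qquad
 \partial_y\varphi_0=(0,\,1,\,-u).
\]
It contains $(0,0,u\beta)=(0,\beta,0)-\beta\,\partial_y\varphi_0$ for every
$\beta\in B_0$. Consider a homogeneous triple of weights $(3+k,4+k,5+k)$
with $k\ge1$. Modulo $\mathcal T$ we remove its first component by the
first equality in \eqref{eq:span}, its second by $\partial_y\varphi_0$, and
its third by the second equality. The monomials $u$ and $u^2$ have weights
too small to occur. Hence every such triple lies in $\mathcal T$.

It follows that the terms of $\varphi-\varphi_0$ of least excess weight $k$
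can be removed by coordinate changes in source and target which differ from
the identity by terms of excess weight $k$. This process converges. So
$\Spec B$ is isomorphic to the image of $\varphi_0$, whose equation is
\[
 \Nm(z+yu+xu^2)=z^3-3x^2yz+xy^3+x^5,\qquad u^3=x.\qedhere
\]
\end{proof}

\end{document}
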